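\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}

\title{\bf Optimal Conforming Delaunay Triangulations:\\ A Quadratic Bound for Planar Straight-Line Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Delaunay triangulation is determined, up to ties, by its vertices, but it need not contain prescribed segments such as boundaries and interfaces. These can be forced into the triangulation by adding vertices, and the number required in the worst case has been unknown since the work of Edelsbrunner and Tan in 1993. For a planar straight-line graph with $n$ vertices and $m$ edges, the known upper bounds are $O(m^2n)$ and $O(n^{5/2})$, whereas the lower bound is $\Omega(mn)$. We close this gap by proving that $O(mn)$ vertices always suffice. In particular, the worst-case size of a conforming Delaunay triangulation is $\Theta(n^2)$. No assumption is made on angles or edge lengths. The construction cuts the plane into cells, carries points through the thin parts of each cell, and absorbs the remaining points with empty discs. Its main analytic ingredient is an inequality for triangle tilings of a rectangle, which shows that a linear number of points per cell controls the displacement caused by the edges inside it.
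\end{abstract}

\section{Introduction}

Delaunay triangulations are a standard tool in interpolation and mesh generation because a set of points is enough to specify them. In many applications, however, the domain comes with segments that no triangle may cross. A coastline separates water from land, and a material interface separates regions governed by different coefficients. Such data form a planar straight-line graph (PSLG), that is, a finite set of vertices together with segments between them that meet only at common endpoints. A triangulation \emph{conforms} to a PSLG if it includes all its vertices and every edge of the PSLG is a union of edges of the triangulation. A conforming Delaunay triangulation usually needs additional vertices, and the basic question is how many.

This question has been approached from several directions. \citet{chew1989} avoided additional vertices by weakening the empty-disc condition, so that the resulting constrained triangulation depends on the segments as well as on the points. Delaunay refinement \citep{ruppert1995,cheng2013} retains the condition, but its output size depends on local feature size and cannot be bounded by the size of the graph. For $n$ vertices and $m$ edges, \citet{et1993} obtained the first polynomial bound, $O(m^2n)$, and observed that $\Omega(mn)$ points can be necessary. \citet{bishop2016} improved the cubic bound to $O(n^{5/2})$ by constructing nonobtuse triangulations, which are always Delaunay. He also obtained $O(n^2)$ for triangulated simple polygons, and asked for an improvement specific to the Delaunay case. Quadratic bounds for general PSLGs are available when angles somewhat larger than $\pi/2$ are allowed \citep{tan1996,bishop2016}, but those triangulations need not be Delaunay. Two mechanisms underlie the polynomial bounds for the Delaunay problem: \emph{bending} and \emph{blocking}.

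First, a point inserted on one edge can force a point on the next edge, and so starts a path across the graph. \citet{bishop2016} showed that such a path may be bent slightly at each step until it joins another path or closes up. The permitted bend is quadratic in the step length, so a path crossing many closely spaced edges is hard to stop. His construction uses about $\sqrt n$ auxiliary paths in each of $O(n)$ regions, which accounts for the extra factor $\sqrt n$.

Second, all chords of an empty disc are Delaunay at once, so a path may end when it reaches the disc. This is the device of \citet{et1993}. Its drawback is that every intersection of the circle with an edge starts a new path. Blocking one path among $K$ edges therefore costs about $K^2$ points.

In this paper, we prove that $O(mn)$ points suffice, which is optimal. We cut the plane into cells that meet about $\sqrt m$ edges each, so that blocking inside a cell costs no more than following one path across the whole graph. Blocking handles the thick parts of a cell. In the thin parts, we show that after $O(\sqrt m)$ points are placed, the edges inside the cell displace a path by less than it can be bent. The global behavior of paths can then be read from a much smaller graph, where auxiliary paths are affordable. The incircle decomposition, the bending estimate and the idea of treating returning paths are due to \citet{bishop2016}. The new ingredients are the displacement estimate and the resulting reduction to a coarser graph.

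Section~\ref{sec:channels} sets up propagation and gives a criterion for paths to stop. Section~\ref{sec:seeds} explains where auxiliary points are placed. Section~\ref{sec:main} describes the construction and states the optimal bound, and Section~\ref{sec:disc} discusses its scope. The proofs are collected in the appendices. Throughout, the constants in $O(\cdot)$ and $\lesssim$ are absolute.

\section{Propagation Through Channels}\label{sec:channels}

\subsection{Delaunay and Gabriel Conditions}

All discs are open. Let $P$ be a finite set that is not contained in a line. A segment with endpoints in $P$ is \emph{Delaunay} if it is a chord of a disc containing no point of $P$. A triangulation with vertex set $P$ is Delaunay if no circumdisc contains a point of $P$. As in \citet{et1993} and \citet{bishop2016}, cocircular points are allowed. We use two standard facts \citep[Chapter~2]{cheng2013}. Pairwise noncrossing Delaunay segments can be completed to a Delaunay triangulation. A triangulation of the convex hull is Delaunay if the two angles opposite each interior edge sum to at most $\pi$.

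A \emph{dissection} of a triangle is a cover of it by finitely many closed subtriangles with disjoint interiors, not necessarily meeting edge to edge. The union of their sides is the \emph{skeleton}. The points of $P$ cut any segment with endpoints in $P$ into \emph{pieces}. We say that $P$ is \emph{Gabriel in} a triangle $\Delta$ if it contains the vertices of $\Delta$ and no point of $P\cap\Delta$ lies in the diametral disc of a piece of a side of $\Delta$.

\begin{lemma}[Gluing]\label{lem:glue}
Suppose that $P\subset\Delta$ is Gabriel in every triangle $\Delta_j$ of a dissection of $\Delta$. Then any Delaunay triangulations of the sets $P\cap\Delta_j$ together form a Delaunay triangulation of $P$, and $P$ is Gabriel in $\Delta$.
\end{lemma}

\subsection{Bands and Capacity}

Take two rays with a common apex and angle $\theta\in(0,\pi)$. On each, take the points whose distance from the apex lies in $[b,c]$, where $0\le b<c$. These two segments are \emph{legs}, and their convex hull is a \emph{strip}. The two points at distance $x$ from the apex \emph{correspond}, and the chord between them has length $w(x)=2x\sin(\theta/2)$. The \emph{capacity} of the strip is
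\[
\kappa=\frac{w(b)w(c)}{2(c-b)}.
\]
A \emph{band} $B$ is a finite sequence of strips in which the second leg of each strip is the first leg of the next, and these two strips lie on opposite sides of that leg. Correspondence identifies all legs isometrically with one interval of \emph{positions}. Its length is the \emph{width} $\rho(B)$. The points with a common position form a \emph{leaf}, and the two extreme leaves are the \emph{sides} of $B$. The capacity $\kappa(B)$ is the sum of the capacities of the strips. Restricting to a subinterval of positions gives a \emph{narrowing} of $B$.

Capacity measures how far a path may be bent. Part (ii) below is a form of the bending estimate of \citet{bishop2016}.

\begin{lemma}[Capacity]\label{lem:cap}
\begin{enumerate}[label=(\roman*)]
\item Narrowing does not decrease capacity.
\item Let $y,y'$ be positions in a strip with $|y-y'|\le\kappa$. The point $y$ on one leg lies outside the diametral discs of the two parts into which $y'$ cuts the other leg.
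\item If $\eta\in(0,1]$ and a strip of $B$ has a chord of length at least $4\rho(B)/\sqrt\eta$, then $\eta\kappa(B)\ge\rho(B)$.
\end{enumerate}
\end{lemma}

\subsection{Routings and Rigid Tracks}

A \emph{channel system} $\cC$ is a finite family of bands, called \emph{channels}, all of whose strips have disjoint interiors. The first and last legs of a channel are its \emph{gates}, and their endpoints are \emph{corners}. A point other than a corner lies in at most two gates. If it lies in two, they are collinear and their channels lie on opposite sides. A \emph{seed set} is a finite set $S$ containing all corners.

The basic example comes from incircles. At each vertex of a triangle, the segments to the two adjacent tangency points are the legs of a strip, called a \emph{wedge}. The three wedges have disjoint interiors, and their legs cover the boundary. The wedges of a dissection $\cD$, each regarded as a channel, form a system $\cW(\cD)$.

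A \emph{crossing} of a channel is a pair $(x,x')$ of positions, one in each gate. It is \emph{straight} if $x=x'$. A finite family of crossings is a \emph{routing} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item It contains the two extreme straight crossings of every channel.
\item For each of its crossings $(x,x')$ with $x\ne x'$, it contains straight crossings of the same channel at positions $b<c$ such that $x,x'\in[b,c]$ and the narrowing to $[b,c]$ has capacity at least $|x-x'|$.
\item Whenever a seed or an end of one of its crossings lies in a gate, it contains a crossing that ends at that point in that gate.
\end{enumerate}
We \emph{realize} a crossing by one point on each leg, moving monotonically from $x$ to $x'$. In each strip we move by at most the capacity of its narrowing to $[b,c]$. By Lemma~\ref{lem:cap}(ii), the realized points of a channel have the following property:
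\begin{equation}\label{eq:compat}
\text{no point on one leg of a strip is in the diametral disc of a piece of the other leg.}
\end{equation}

A \emph{walk} is a nonempty sequence of directed straight crossings, called \emph{steps}. Each step starts where the previous one ends, in a collinear gate, and continues on the opposite side. A \emph{track} is a walk in which no step starts or ends at a seed. For a track $\gamma$, let $B(\gamma)$ be the widest band around $\gamma$ that runs through the same channels and has no seed in the relative interior of any of its intervals on the gates. Since corners are seeds, each side of $B(\gamma)$ passes through a seed.

A walk is a \emph{circuit} if its first and last gates lie on one line and it arrives at that line from the side opposite to the one into which it departed. Correspondence across a strip is a rotation that carries the forward normal of one leg to that of the other. Correspondence along a circuit is therefore a translation of the line. Its length $h(\gamma)$ is the \emph{drift}.

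For $\eta\in(0,1]$, a track $\gamma$ is \emph{$\eta$-flexible} if
\[
\eta\kappa(B(\gamma))\ge\rho(B(\gamma)),\qquad\text{or}\qquad \gamma\text{ is a circuit and }\eta\kappa(B(\gamma))\ge h(\gamma).
\]
It is \emph{$\eta$-rigid} if no subtrack of consecutive steps is $\eta$-flexible. By Lemma~\ref{lem:cap}(i), adding seeds creates no new rigid tracks. When $\eta=1$, the first condition lets a path join a side of the band, and the second lets it close up.

\begin{proposition}[Termination]\label{prop:term}
Let $\nu=|S|+|\cC|$, and suppose that no $1$-rigid track has $L$ steps. Then there is a routing with $O(\nu L)$ crossings that includes every straight crossing with an end at a seed. Only $O(\nu)$ ends of its crossings lie in just one gate.
\end{proposition}

\section{Seed Placement}\label{sec:seeds}

\subsection{Seeds for Circuits}

Proposition~\ref{prop:term} reduces our task to excluding long rigid tracks with few seeds. The first tool plays the role of the return regions of \citet{bishop2016}. A \emph{$k$-hook} is a walk with at most $k$ steps whose first and last gates are collinear. A hook must turn quickly, which provides capacity.

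\begin{proposition}[Circuit seeds]\label{prop:circuit}
Let $\cD$ have $M$ triangles, let $k,L\ge1$, and let $\eta\in(0,1]$. There are $O(M\sqrt{k/\eta}\,\log(2L/\eta))$ points on the skeleton with the following property. If they are seeds, then no $\eta$-rigid track of $\cW(\cD)$ with at most $L$ steps contains two circuits that have no common step and each contain a $k$-hook.
\end{proposition}

\begin{corollary}\label{cor:circuit}
There are $O(M^{3/2}\eta^{-1/2}\log(2M/\eta))$ points such that, if they are seeds, no $\eta$-rigid track of $\cW(\cD)$ crosses a wedge three times in the same direction. In particular, none has more than $12M$ steps.
\end{corollary}

\subsection{Seeds for Cells}

Corollary~\ref{cor:circuit} is too expensive to apply to the input graph itself. To apply it to a coarser dissection, we must compare a cell containing many edges with the same cell when it is empty. The comparison rests on the following inequality.

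\begin{theorem}[Tiling inequality]\label{thm:tiling}
Let an axis-parallel rectangle be tiled by $N$ triangles, each with a vertical side. For a triangle $T$, let $w_T(x)$ be the length of its vertical section at abscissa $x$, and let $g_T$ be the larger absolute slope of its other two sides. Then, integrating over the base of the rectangle,
\[
\int\frac{\sum_T g_Tw_T(x)}{\sum_T w_T(x)^2}\,dx\lesssim N.
\]
\end{theorem}

After a projective change of coordinates, the numerator bounds the displacement of a path, and the denominator measures the available bending. Their ratio bounds the density of seeds needed to offset the displacement. It is essential that Theorem~\ref{thm:tiling} has no logarithmic factor, since any loss would pass to the final bound.

Suppose that channels inside a triangle $\Delta$ have their gates on $\partial\Delta$. The components of the rest of $\partial\Delta$ are \emph{doors}. For a point $z$ on a side of $\Delta$, let $\varphi(z)$ be its distance to the nearer of the lines containing the other two sides.

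\begin{proposition}[Cell structure]\label{prop:cell}
Let a right triangle $\Delta$ be dissected into at most $K$ triangles. There is a system of $O(K)$ channels, each made of narrowings of at most $K$ distinct wedges of the dissection. Each channel joins the two legs of a wedge $W$ of $\Delta$ itself, and every vertex of $\Delta$ lies in a gate. For each $\eta\in(0,1]$, there are $O(K/\eta)$ \emph{marks} on $\partial\Delta$, including the corners of these channels and of the wedges of $\Delta$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $B$ be a narrowing of a channel with no mark in the relative interior of either gate. Correspondence across $B$ differs from correspondence across $W$ by a translation of length at most $\eta\kappa(B)/8$. For one gate $I$ of $B$, the capacity $\kappa_W(I)$ of the narrowing of $W$ with leg $I$ satisfies $\kappa_W(I)\lesssim K\kappa(B)$.
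\item An open segment $e$ in a door that contains no mark has length at most $\varphi(z)/2$ for every $z\in e$.
\item The diametral disc of such a segment meets no leg of a channel, and it meets $\partial\Delta$ only in $e$. Disjoint such segments have disjoint diametral discs.
\end{enumerate}
\end{proposition}

Part (iii) allows paths to be blocked at doors. Part (i) allows rigidity to pass from the channels to the empty cells.

\begin{proposition}[Transfer of rigidity]\label{prop:transfer}
Let $\cD$ be a dissection into right triangles, each further dissected into at most $K$ triangles. Let $\cC$ consist of all channels given by Proposition~\ref{prop:cell}, and let the seeds include all marks for $\eta$. Suppose that $\cC$ has an $\eta$-rigid track with at most $L$ steps. Then $\cW(\cD)$ has a $c_0\eta/(K+L)$-rigid track through the same sequence of directed wedges of $\cD$, where $c_0\in(0,1]$ is an absolute constant.
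\end{proposition}

\section{Construction and Size Bounds}\label{sec:main}

\subsection{Nested Dissections}

We use the cutting theorem of \citet{dbs1995} in the case without crossings. Given a triangle, $m$ noncrossing segments and $r\ge1$, it provides a dissection into $O(r)$ triangles whose interiors each meet at most $m/r$ segments. Common endpoints cause no difficulty, since one can shorten the segments and pass to a limit. Drawing altitudes makes all the triangles right.

Let $G$ be a PSLG with $n$ vertices and $m\ge1$ edges, so that $m\le3n$. Put $r=\lceil m^{1/4}\rceil$ and enclose $G$ in a triangle. We form three nested dissections.
\begin{itemize}
\item $\cD_0$ has $O(r)$ right triangles, whose interiors each meet at most $r^3$ edges of $G$.
\item $\cD_1$ cuts each triangle of $\cD_0$ into at most $K_0=O(r)$ right triangles, whose interiors each meet at most $r^2$ edges.
\item $\cD_2$ cuts each triangle of $\cD_1$, edge to edge, into at most $K_1=O(r^2)$ triangles, so that its skeleton contains the edges of $G$.
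\end{itemize}
For $j=0,1$, let $\cC_j$ be the channel system obtained by applying Proposition~\ref{prop:cell} to the triangles of $\cD_j$, as dissected by $\cD_{j+1}$. The dissection $\cD_0$ serves only to save a logarithmic factor in the next result.

\begin{proposition}[Short rigid tracks]\label{prop:short}
There is a seed set $S_*$ of $O(m)$ points on the skeleton of $\cD_1$ such that, for every seed set containing $S_*$, all $1$-rigid tracks of $\cC_1$ have $O(\sqrt m)$ steps.
\end{proposition}

\subsection{Construction Steps}\label{sec:steps}

Let $V$ consist of the vertices of $G$ and of $\cD_2$. Let $Q$ contain the points of $V$ on the skeleton of $\cD_2$. For each point of $V$ interior to a triangle of $\cD_2$, add to $Q$ its nearest point on each of the three sides.

\begin{enumerate}[label=(\roman*)]
\item \textit{Seeds.} Start with $S_*$ and the points of $Q$ on the skeleton of $\cD_1$. For each point of $Q$ on a leg of a channel of $\cC_1$, add an end of its leaf. For each point of $V$ interior to a triangle of $\cD_1$, add its nearest point on each of the three sides.
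\item \textit{Global routing.} Apply Proposition~\ref{prop:term} to $\cC_1$. Let $P_1$ consist of the seeds and the ends of the crossings.
\item \textit{Caps.} For $\Delta\in\cD_1$, the set $P_1$ cuts the doors of $\Delta$ into pieces. Their diametral discs are the \emph{caps} of $\Delta$.
\item \textit{Local routing.} Remove the strips of $\cC_1$ from the wedges of $\cD_2$ in $\Delta$. The remaining strips form the \emph{residual} channel system. Apply Proposition~\ref{prop:term} to it with the following seeds:
\begin{itemize}
\item the corners of the residual strips and of the wedges of $\cD_2$ in $\Delta$;
\item the points of Corollary~\ref{cor:circuit} for the triangulation of $\Delta$, with $\eta=1$;
\item the points of $Q\cap\Delta$ and the points of $P_1$ in the doors of $\Delta$;
\item the endpoints of all chords that the caps cut on edges of $\cD_2$ in $\Delta$.
\end{itemize}
\item \textit{Deletion.} Let $Y_\Delta^*$ consist of $(P_1\cup V)\cap\Delta$ and the realized points of all global and local crossings in $\Delta$. Delete those in the caps of $\Delta$ to obtain $Y_\Delta$, and put $P=\bigcup_\Delta Y_\Delta$.
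\end{enumerate}

The last step is what confines the local paths to their cell. Any new point that they place on a door lies in a cap and is deleted, so it has no effect on the neighboring cell.

\subsection{Optimal Worst-Case Size}

The following theorem is our main result. Its proof is in Appendix~\ref{app:main}.

\begin{theorem}[Conforming Delaunay triangulation; optimal size]\label{thm:main}
Every PSLG with $n$ vertices and $m\ge1$ edges has a conforming Delaunay triangulation with $O(mn)$ vertices. In particular, $O(n^2)$ vertices always suffice.
\end{theorem}

Theorem~\ref{thm:main} matches the known lower bound \citep{et1993}, which we recall for $n\ge4m$. Put $q=\lfloor n/4\rfloor$. Take the vertices $(4i,\pm1)$ for $1\le i\le q$, and $m$ horizontal edges over $[0,4q+4]$ at heights in $(-1,1)$. If a piece of an edge spans the abscissae $[4i-2,4i+2]$, then every disc with that chord contains $(4i,1)$ or $(4i,-1)$. Each edge therefore needs at least $q$ new vertices. Thus the worst-case size is $\Theta(mn)$ in this range, and $\Theta(n^2)$ as a function of $n$ alone.

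\section{Discussion}\label{sec:disc}

We determined the worst-case size of planar conforming Delaunay triangulations up to a constant factor. The added vertices may all be placed on the edges of the input, because removing other added points leaves every empty disc empty. It also follows that any continuous piecewise polynomial on a planar triangulation with $n$ vertices is a piecewise polynomial of the same degree on a Delaunay refinement with $O(n^2)$ vertices, without any shape regularity.

The argument uses the freedom of the Delaunay condition in step (v). A chord of a cap is Delaunay, but its diametral disc need not be empty. Theorem~\ref{thm:main} therefore gives no bound for Gabriel or nonobtuse triangulations. We have not optimized the constants or analyzed the running time, and a practical algorithm with the same size guarantee would be of interest.

\appendix

\section{Proofs for Section~\ref{sec:channels}}

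\begin{proof}[Proof of Lemma~\ref{lem:glue}]
The triangulations agree along common boundaries, where their edges are the pieces determined by $P$. The angle opposite such a piece is at most $\pi/2$. Hence the angle criterion holds at every interior edge. For a piece of $\partial\Delta$, the adjacent triangle has opposite angle at most $\pi/2$, so its empty circumdisc contains the inner half of the diametral disc.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cap}]
A strip has $\kappa=0$ if $b=0$, and otherwise $1/(2\kappa)=\int_b^c w(x)^{-2}dx$. This gives (i).

The point at distance $y$ on one ray lies in the diametral disc of $[b',c']$ on the other ray exactly when $y^2-y(b'+c')\cos\theta+b'c'<0$, that is,
\begin{equation}\label{eq:encroach}
(y-b')(c'-y)>\tfrac12w(y)\{w(b')+w(c')\}.
\end{equation}
This requires $b'<y<c'$. If $y'<y<c$, part (i) gives $y-y'\le w(y)w(c)/\{2(c-y)\}$, so \eqref{eq:encroach} fails for $[y',c]$. The case $b<y<y'$ is the same, which proves (ii).

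For (iii), $w$ is $2$-Lipschitz, so $w\ge2\rho/\sqrt\eta$ on the whole strip. Its capacity is then at least $2\rho/\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:term}]
There are $O(\nu)$ pairs of a seed and a gate containing it. From each pair, follow straight crossings for $L$ steps, stopping early at a seed or at a point that lies in only one gate. Call these crossings the \emph{base}. They satisfy (R1), and (R3) can fail only at the last points of these walks.

If a track $\gamma$ has at most $L$ steps, both sides of $B(\gamma)$ consist of base crossings. Indeed, each side passes through a seed, walks were started from every seed into every gate containing it, and continuation at other points is unique.

We attach a tail to each last point at which (R3) fails. Continue straight for up to $L$ steps. If this reaches a seed or a point in only one gate, use that continuation as the tail. Otherwise it is a track with $L$ steps, and it contains a $1$-flexible subtrack $\gamma$. Let the tail go straight to the first point $z$ of $\gamma$, and then run through $B(\gamma)$ as follows.

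If $\kappa(B(\gamma))\ge\rho(B(\gamma))$, move monotonically to a side, shifting in each channel by at most the capacity of that part of $B(\gamma)$. Otherwise $\gamma$ is a circuit with $\kappa(B(\gamma))\ge h(\gamma)$. Move in the same way by a total of $h(\gamma)$, in the direction that returns the tail to $z$. If a side is reached first, stay on that side.

The crossings of the tail satisfy (R2), with the sides of $B(\gamma)$ as the straight crossings. At each of its intermediate points, and at $z$, one crossing arrives and another leaves. It ends at $z$ or at a point of the base. Hence (R3) holds everywhere once all tails are attached. Each tail has at most $L$ crossings. A point in only one gate is a seed or the last point of a base walk or a tail, so there are $O(\nu)$ such points.
\end{proof}

\section{Proofs of Proposition~\ref{prop:circuit} and Corollary~\ref{cor:circuit}}

\begin{proof}[Proof of Proposition~\ref{prop:circuit}]
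We may assume $k\le L$. The \emph{route} of a walk is its sequence of directed wedges. Being a circuit or a hook depends only on the route, as does the drift.

\emph{Step 1: one circuit.} Fix the route of a circuit with at most $L$ steps that contains a $k$-hook. Suppose that the walks with this route fill a band with positions $[0,\rho]$. We place points on its first leg so that every narrowing $[b,c]$ with none of them in its interior satisfies $\eta\kappa\ge\min(c-b,h)$. If $h=0$, no points are needed. Otherwise place a point at $\rho/2$ and, by symmetry, consider $[b,c]\subset[0,\rho/2]$.

The angles $\theta_i$ of the hook sum to at least $\pi/2$. If they did not, every chord would have a positive component along the initial forward normal, and the hook could not return to its line. Thus $\sum_i2\sin(\theta_i/2)\ge1$. A position $x\le\rho/2$ is at distance at least $x$ from the apex of every strip. By the Cauchy--Schwarz inequality,
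\[
\eta\kappa\ge\frac{bc}{\Lambda^2(c-b)},\qquad\Lambda=\sqrt{2k/\eta}.
\]
This suffices when $c\le(1+1/\Lambda)b$ or $b\ge\Lambda^2h$. Moreover, every leaf has a chord of length at least $h/L$, so Lemma~\ref{lem:cap}(iii) applies when $c\le x_0:=\sqrt\eta\,h/(4L)$. It is therefore enough to use the positions $x_0(1+1/\Lambda)^j$, $j\ge0$, up to the first that exceeds $\Lambda^2h$. Their number is $O(\Lambda\log(2L/\eta))$.

\emph{Step 2: choosing $O(M)$ circuits.} A \emph{germ} consists of a corner $z$, a gate containing it, and a direction along the gate. There are $O(M)$ germs. A route \emph{belongs} to a germ if all points of the gate sufficiently near $z$ in that direction start a walk with that route, entering through that gate. Continuation away from corners is unique, so of two routes belonging to one germ, one is an initial part of the other. For each germ, take the shortest route belonging to it that contains a circuit with a $k$-hook, if there is one with at most $L$ steps. Apply Step 1 to one such circuit.

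Suppose that a track with at most $L$ steps contains two circuits as in the statement. Widen it to a band until a side meets a corner. One of the two circuits lies entirely after that corner or entirely before it, and by reversing the track we may assume the former. The remaining route then belongs to a germ. Hence the track contains the circuit chosen for that germ, which is $\eta$-flexible by Step 1.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuit}]
Take $k=L=12M+1$. There are $6M$ directed wedges, so a track that uses one of them three times has an initial part with at most $L$ steps that also does so. Three uses give two circuits with no common step, each of which is a $k$-hook.
\end{proof}

\section{Proof of Theorem~\ref{thm:tiling}}

Write $H(x)=\sum_Tg_Tw_T(x)$ and $\sigma(x)=\sum_Tw_T(x)^2$. We ignore the finitely many abscissae of vertices. Let $I_T=[a_T,b_T]$ be the horizontal projection of $T$. The \emph{tip} of $T$ is the endpoint of $I_T$ at which $w_T$ vanishes, and $d_T$ is its distance from $x$. The variables $v,\tau,w,k$ range over integer powers of two.

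Put $\varepsilon=10^{-6}$. Among the triangles with $x\in I_T$, define
\begin{align*}
\cG^0&=\{T:|I_T|\le2\tau\},\\
\cG^+&=\{T:b_T\le x+\tau,\ a_T\le x-\tau,\ d_T\ge\varepsilon\tau\},\\
\cG^-&=\{T:a_T\ge x-\tau,\ b_T\ge x+\tau,\ d_T\ge\varepsilon\tau\}.
\end{align*}
Let $\lambda^0_\tau,\lambda^+_\tau,\lambda^-_\tau$ be the sums of $w_T(x)$ over these families, and put $\lambda_\tau=\min(\lambda^+_\tau,\lambda^-_\tau)$.

\medskip\noindent\emph{Step 1: a pointwise bound.} We show that
\begin{equation}\label{eq:pointwise}
H(x)\lesssim\sum_\tau\frac{(\lambda^0_\tau+\lambda_\tau)^2}{\tau}.
\end{equation}
We begin with a covering argument in the style of the good-$\lambda$ inequalities of \citet{bg1970}. On the vertical line at $x$, let $F_v$ be the union of the sections of the triangles with $g_T\ge v$. Then $Z=\sum_vv|F_v|$ satisfies $H\le Z\le2H$.

Put $\alpha=1/144$. Around each point of $F_v$, take the longest centered interval $Y$ in which $F_v$ has density at least $\alpha$. The density is exactly $\alpha$ in $Y$, and is smaller in the concentric dilates $3Y$ and $9Y$. By compactness and Vitali's covering lemma, we can select finitely many $Y$ such that the intervals $3Y$ are disjoint and the intervals $9Y$ cover $F_v$. Thus $|F_v|\le9\alpha\sum|Y|$. Call a selected interval \emph{good} if
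\[
|F_{v/2}\cap3Y|<|Y|/2\qquad\text{and}\qquad|F_{128v}\cap Y|<\alpha|Y|/2.
\]
Then
\[
|F_v|\le18\alpha|F_{v/2}|+18|F_{128v}|+9\alpha\sum_{Y\text{ good}}|Y|.
\]
Multiply by $v$ and sum. Since $36\alpha+18/128<1/2$, the first two terms can be absorbed, giving
\begin{equation}\label{eq:good}
H\le\sum_v\sum_{Y\text{ good}}v|Y|.
\end{equation}

Fix a good $Y$, and choose $\tau$ with $2|Y|\le v\tau<4|Y|$. We claim that triangles with $g_T<128v$ and $b_T\le x+\tau$ cover length at least $\alpha|Y|/2$ in $3Y$. This is clear if every triangle with $g_T\ge v$ that meets $Y$ has $b_T\le x+\tau$. Otherwise one such triangle $T$ extends beyond $x+\tau$. By symmetry, assume that it has a side $e$ of slope at least $v$.

The section of $T$ lies within $3\alpha|Y|$ of $Y$. Hence the interval $U$ of length $(1-3\alpha)|Y|$ immediately above $e$ lies in $3Y$. It also lies in the rectangle, because $e$ rises by at least $2|Y|$ before $x+\tau$. Consider a triangle $T'$ with $g_{T'}<v/2$ that overlaps $U$. It lies above $T$, and its lower side is at most $|Y|$ above $e$. This distance shrinks at a rate greater than $v/2$, so $b_{T'}\le x+\tau$. Such triangles cover length at least $(1/2-3\alpha)|Y|$ in $U$, which proves the claim.

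Among the triangles in the claim that meet $3Y$, let $T_1,\dots,T_j$, from bottom to top, be those outside $\cG^0\cup\cG^+$. They extend to the left as far as $x-\tau$, and their tips lie in $(x,x+\varepsilon\tau)$. Let $l_i$ and $u_i$ be their lower and upper slopes. Their order is the same at $x-\tau$, so $\tau(l_{i+1}-u_i)$ is at most the distance between the sections of $T_i$ and $T_{i+1}$ at $x$. Therefore
\[
\sum_i(l_i-u_i)=l_1-u_j+\sum_{i<j}(l_{i+1}-u_i)\le256v+\frac{3|Y|}{\tau}\le258v.
\]
Their sections thus have total length at most $258\varepsilon v\tau\le\alpha|Y|/4$. Consequently, $\cG^0\cup\cG^+$ covers length at least $\alpha|Y|/4$ in $3Y$. By reflection, so does $\cG^0\cup\cG^-$.

For fixed $v$ and $\tau$, the corresponding good intervals therefore have total length $O(\lambda^0_\tau+\lambda_\tau)$. If there is at least one, then also $v\lesssim(\lambda^0_\tau+\lambda_\tau)/\tau$. Summing the geometric series over $v$ in \eqref{eq:good} gives \eqref{eq:pointwise}.

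\medskip\noindent\emph{Step 2: short triangles.} The Cauchy--Schwarz inequality gives $(\lambda^0_\tau)^2\le|\cG^0|\sigma$. Hence
\begin{equation}\label{eq:short}
\int\sum_\tau\frac{(\lambda^0_\tau)^2}{\tau\sigma}\,dx\le\sum_T|I_T|\sum_{\tau\ge|I_T|/2}\frac1\tau\le4N.
\end{equation}

\medskip\noindent\emph{Step 3: triangles of small rank.} Define the \emph{rank} of $T$ by $k_T=\inf_{x\in I_T}\sigma(x)/w_T(x)^2\ge1$, and choose $x_T\in I_T$ with $\sigma(x_T)\le2k_Tw_T(x_T)^2$. We claim that there is an absolute constant $C_1$ such that, for all $x$, $\tau$ and $q>0$,
\begin{equation}\label{eq:rank}
\sum_{T\in\cG^\pm:\,k_T\le q}w_T(x)\le C_1\sqrt{q\sigma(x)}.
\end{equation}
Consider the triangles in $\cG^+$ with $k_T\le q$ and $w\le w_T(x)<2w$. Split them into four classes according to the side of $x$ on which the tip lies and the side on which $x_T$ lies. For $x'\in I_T$,
\[
w_T(x')=w_T(x)\bigl(1\pm|x'-x|/d_T\bigr),
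\]
with the minus sign when $x'$ lies toward the tip.

In a class where $x_T$ lies toward the tip, choose $T$ with the least $d_T$. Every $T'$ in the class then extends to $x_T$, and $w_{T'}(x_T)\ge w_T(x_T)/2$. In a class where $x_T$ lies away from the tip, choose $T$ with the least $|x_T-x|$. Again every $T'$ in the class extends to $x_T$. If the tips are on the left, all factors $1+|x_T-x|/d_{T'}$ lie in $[1,2]$. If they are on the right, all $d_{T'}$ lie in $[\varepsilon\tau,\tau]$. In either case, $w_{T'}(x_T)\ge\varepsilon w_T(x_T)/2$.

Since $\sigma(x_T)\le2qw_T(x_T)^2$, each class has at most $8q/\varepsilon^2$ members. It also has at most $\sigma(x)/w^2$ members. The sum in \eqref{eq:rank} is therefore at most a constant times $\sum_w\min\{qw,\sigma(x)/w\}\lesssim\sqrt{q\sigma(x)}$. The argument for $\cG^-$ is symmetric.

\medskip\noindent\emph{Step 4: summation.} Put $\beta=1/(4C_1^2)$. For each $k$, let $\mu_k$ place mass $\sqrt{k/k_T}$ at both endpoints of $I_T$ for every $T$ with $k_T>\beta k$. Summing a geometric series for each triangle shows that the total masses satisfy $\sum_k\|\mu_k\|\lesssim N$.

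Say that $(x,\tau)$ has \emph{type $k$} if $k\le\lambda_\tau^2/\sigma<2k$. For such a pair, \eqref{eq:rank} shows that the triangles in $\cG^+$ with $k_T>\beta k$ have total section length at least $\sqrt{k\sigma}/2$. The same holds for $\cG^-$. Since $w_T\le\sqrt{\sigma/k_T}$, we obtain
\begin{equation}\label{eq:mass}
\mu_k\bigl((x,x+\tau]\bigr)\ge k/2,\qquad\mu_k\bigl([x-\tau,x)\bigr)\ge k/2.
\end{equation}
Scanning from left to right, choose at most $2\|\mu_k\|/k$ atoms so that each complementary open interval $J$ has mass less than $k/2$. If $x\in J$ and \eqref{eq:mass} holds, then $J$ is bounded and $|J|\le2\tau$. The pairs of type $k$ therefore contribute at most
\[
\sum_{J\text{ bounded}}|J|\sum_{\tau\ge|J|/2}\frac{2k}{\tau}\le16\|\mu_k\|
\]
to $\int\sum_\tau\lambda_\tau^2/(\tau\sigma)\,dx$. The sum over $k$ is $O(N)$. Together with \eqref{eq:pointwise} and \eqref{eq:short}, this proves the theorem.\qed

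\section{Proofs of Propositions~\ref{prop:cell} and~\ref{prop:transfer}}

\begin{proof}[Proof of Proposition~\ref{prop:cell}]
We treat each wedge $W$ of $\Delta$ separately. Put its apex at the origin and its legs on the lines $y=\pm tx$, where $t=\tan(\theta/2)\le1$. Then $W=\Delta\cap\{x\le\xi_*\}$ for some $\xi_*$, and the third side lies in $\{x>\xi_*\}$. Let $0=\xi_0<\xi_1<\cdots$ list $0$, $\xi_*$, and the abscissae between them of the vertices of the dissection. They divide $W$ into $O(K)$ vertical slabs. In a slab $(\xi,\xi')$, call an abscissa $x>0$, or a point with that abscissa, \emph{$j$-deep} if $\xi e^{jt}\le x\le\xi'e^{-jt}$.

\medskip\noindent\emph{Step 1: channels.} At most $K$ triangles meet a given open slab, and they are stacked vertically. Two sides of the $i$th triangle span the slab and meet at a vertex $o_i$ outside it. Fill the region between them with lines through $o_i$. This gives a continuous ordered family of lines $y=p+sx$, each of which stays in $W$ over the slab.

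Write $u=y/x\in[-t,t]$. At a $2$-deep point, comparing the line at the abscissae $xe^{\pm2t}$ gives $|p|\le xt/\sinh(2t)\le x/2$. Since $s=u-p/x$,
\[
|s|\le3/2,\qquad1+su\ge1+u^2-|u|/2\ge15/16.
\]
The orthogonal trajectories of the family are made of circular arcs centered at the $o_i$. Along them $dx=-s\,dy$, and hence
\[
(1+su)\,dy=x\,du,\qquad|d\log x|\le2\,|du|
\]
as long as they are $2$-deep. Thus $u$ is monotone. A trajectory starting at an $8$-deep point of the lower leg reaches the upper leg with a total variation in $\log x$ of at most $4t$. In particular, it remains $4$-deep.

Next we check that it passes through the wedge at $o_i$ of the $i$th triangle. At its entry point, grow a disc in that triangle, tangent to the entry side, until the disc touches the boundary again. For any disc in $\{|y|\le tx\}$, the ratio of the extreme abscissae is at most $(t+\sqrt{1+t^2})^2\le e^{2t}$. Our disc is therefore $2$-deep, so it touches the other side through $o_i$. It is no larger than the incircle, so the entry point lies on a leg of the wedge at $o_i$.

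If the $8$-deep points of the lower leg form a nondegenerate segment, its closure is thus the first gate of a channel. The other gate contains all $12$-deep points of the upper leg. Channels from different slabs or wedges have disjoint interiors. In the first slab all lines pass through the origin, which lies in both gates, and correspondence agrees with that of $W$.

\medskip\noindent\emph{Step 2: displacement.} Along a trajectory, the coordinate $\zeta=(x+sy)/\sqrt{1+s^2}$ on the current line satisfies $d\zeta=pf(s)\,ds$, where $f(s)=(1+s^2)^{-3/2}$. On the legs of $W$, $\zeta$ is the distance from the origin. Correspondence across the channel therefore differs from that across $W$ by the constant $\delta=\int pf(s)\,ds$, integrated along the family of lines. We use this formula to define $\delta$ on every slab.

Fix $x$ in the slab and parametrize the lines by $u=s+p/x$. Then $p(u)$ is linear across each triangle and vanishes at $u=\pm t$. Put $F(u,p)=\int_0^pf(u-q/x)\,dq$. Direct differentiation shows that the form
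\[
pf(u-p/x)(du-dp/x)-F(u,p)\,du
\]
is closed. It vanishes on $p=0$, so
\begin{equation}\label{eq:delta}
|\delta|=\Bigl|\int_{-t}^tF(u,p(u))\,du\Bigr|\le\int_{-t}^t|p(u)|\,du.
\end{equation}

Let $\omega(x)$ be the vector of the lengths of the vertical sections of the triangles at $x$. We claim that
\begin{equation}\label{eq:total}
\int_{\xi_1}^{\xi_*}\frac{|\delta|}{\|\omega(x)\|^2}\,dx\lesssim K.
\end{equation}
Add at most one triangle to $\Delta$ so that the side opposite the origin becomes vertical. Split each triangle vertically through its middle vertex, and discard $\{x<\xi_1/2\}$. The projective map $(x,y)\mapsto(1/x,y/x)$ takes what remains to a rectangle, and takes $y=p+sx$ to a line of slope $p$. The tiles become triangles with a vertical side, except that the truncated ones become axis-parallel rectangles on which $p=0$. Split those by diagonals.

In this tiling, the numerator of Theorem~\ref{thm:tiling} at $1/x$ is at least the last integral in \eqref{eq:delta}. The denominator is at most $\|\omega(x)\|^2/x^2$. Since $|d(1/x)|=dx/x^2$, the theorem gives \eqref{eq:total}.

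\medskip\noindent\emph{Step 3: proof of (i).} In each slab, $\omega$ is affine with nonnegative entries, so its direction turns monotonically through at most $\pi/2$. One cut reduces this to $\pi/4$ on each part. By \eqref{eq:total}, a total of $O(K/\eta)$ further cuts ensures that $\int|\delta|\,\|\omega\|^{-2}dx\le c\eta$ on each part, where $c$ is a small absolute constant. Mark the points of the lower leg at these cuts.

Let the lower gate $I$ of $B$ have abscissae $[x_1,x_2]$. If $x_1=0$, then $\delta=\kappa_W(I)=0$. Otherwise, consider the $i$th strip of $B$. Since $|s|\le3/2$, its angle is comparable to the difference of its two slopes. The side of $B$ starting at $x_j$ stays within a factor $e^{4t}$ of that abscissa, whereas the abscissa of $o_i$ lies outside $(x_je^{-8t},x_je^{8t})$. The horizontal distance of that side from $o_i$ is therefore at least $(1+e^4)^{-1}$ times that of $x_j$. Hence its chord in this strip has length at least a constant times $\omega_i(x_j)$. As $|I|\le\sqrt2(x_2-x_1)$,
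\begin{equation}\label{eq:kappa}
\kappa(B)\gtrsim\frac{\langle\omega(x_1),\omega(x_2)\rangle}{x_2-x_1}\gtrsim\frac{\|\omega(x_1)\|\,\|\omega(x_2)\|}{x_2-x_1}.
\end{equation}
The convex function $\|\omega\|$ lies below its linear interpolant on $[x_1,x_2]$, so
\[
\int_{x_1}^{x_2}\frac{dx}{\|\omega\|^2}\ge\frac{x_2-x_1}{\|\omega(x_1)\|\,\|\omega(x_2)\|}.
\]
Thus $|\delta|\le\eta\kappa(B)/8$ if $c$ is small enough. Finally, $\|\omega(x)\|\ge2tx/\sqrt K$, and $2tx$ is the chord length of $W$. So \eqref{eq:kappa} also gives $\kappa_W(I)\lesssim K\kappa(B)$.

\medskip\noindent\emph{Step 4: proof of (ii).} Let $z$ lie on a leg of $W$. Its distance to the line of the other leg is $|z|\sin\theta\ge t|z|$. The same estimate at the other end of the side shows that its distance to the line of the third side is at least the inradius, which is at least $t|z|$. Hence $\varphi(z)\ge t|z|$.

By Step 1, the abscissa of each door point on a leg of $W$ is within a factor $e^{12t}$ of some $\xi_i>0$. On both legs, mark the abscissae $\xi_*e^{-jt/4}$, $j=0,1,\dots$, that are within a factor $e^{13t}$ of some $\xi_i>0$. This adds $O(K)$ marks and gives (ii), since $e^{t/4}-1\le t/2$. We also mark all corners.

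\medskip\noindent\emph{Step 5: proof of (iii).} A disc in question with center $z$ has radius at most $\varphi(z)/4$. It therefore avoids the other two sides, and discs on different sides are disjoint. Discs with disjoint diameters on the same side are also disjoint.

Suppose that the disc meets a leg of a channel, and use the coordinates of that channel. If $z$ has abscissa $x$, then $\varphi(z)\le2tx$, so all abscissae in the disc are within a factor $e^t$ of $x$. Hence $z$ lies in the slab of the channel, and thus on a leg of $W$, say the lower one. It then lies on or below every line of the family. A trajectory moves along the upward normal of its current line, so its distance from $z$ never decreases. Every trajectory of the channel starts in a gate, and hence outside the disc. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Let $\gamma$ be the given track and let $\gamma_1$ be any subtrack. Write $\rho$ and $\kappa$ for the width and capacity of $B(\gamma_1)$. The translations in Proposition~\ref{prop:cell}(i) along $\gamma_1$ have total length $E\le\eta\kappa/8<\rho/8$.

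Consider the walks of $\cW(\cD)$ that follow the same wedges and lie in the intervals of $B(\gamma_1)$ at every gate. They form a band $B^\circ(\gamma_1)$ with no seed in the relative interior of a leg. Each of its legs $J$ is obtained from the corresponding interval $I$ by removing at most $2E$ at each end. In particular, its width is at least $\rho/2$.

Write $I=[b,c]$ in terms of distance from the apex of an adjacent wedge $W$. Since $2E\le c$, we have $2Ec/(c-b)\le2E+bc/(c-b)$. Together with $\theta\le\pi/2$, this gives
\[
\kappa_W(J)\le4\sin^2(\theta/2)\frac{(b+2E)c}{c-b}\le4\kappa_W(I)+4E.
\]
Summing and using Proposition~\ref{prop:cell}(i), we obtain $\kappa(B^\circ(\gamma_1))\le C(K+L)\kappa$ for an absolute constant $C\ge1$.

Let $\gamma'$ be an interior leaf of $B^\circ(\gamma)$, and let $\gamma_1'$ be its subtrack corresponding to $\gamma_1$. Then $\gamma_1'$ is an interior leaf of $B^\circ(\gamma_1)$, so this band is a narrowing of $B(\gamma_1')$. With $\eta'=\eta/\{2C(K+L)\}$, Lemma~\ref{lem:cap}(i) gives
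\[
\eta'\kappa(B(\gamma_1'))\le\eta\kappa/2<\rho/2\le\rho(B(\gamma_1')).
\]
If $\gamma_1'$ is a circuit, so is $\gamma_1$, and $h(\gamma_1')\ge h(\gamma_1)-E>\eta\kappa/2$. Thus no subtrack of $\gamma'$ is $\eta'$-flexible.
\end{proof}

\section{Proofs for Section~\ref{sec:main}}\label{app:main}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Put
\[
L_1=180|\cD_1|+1,\quad L_0=12|\cD_0|+1,\quad\eta_1=\frac{c_0}{K_1+L_1},\quad\eta_0=\frac{c_0\eta_1}{K_0+L_0}.
\]
Then $L_1$ and $1/\eta_1$ are $O(r^2)$, and $1/\eta_0=O(r^3)$. Let $S_*$ consist of the following points.
\begin{enumerate}[label=(\alph*)]
\item The marks for $\cC_1$ with $\eta=1$, and those for $\cC_0$ with $\eta=\eta_1$. There are $O(r^4)$.
\item The points of Corollary~\ref{cor:circuit} for $\cD_0$ and $\eta_0$. There are $O(r^3\log(2r))$.
\item The points of Proposition~\ref{prop:circuit} for $\cD_1$, with $k=3K_0$, $L=L_1$ and $\eta=\eta_1$. There are $O(r^{7/2}\log(2r))$.
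\item The $O(r^2)$ marks for $\cC_0$ with $\eta=1$, and points cutting each resulting piece of a door into $\lceil6K_0/\sqrt{\eta_1}\rceil$ equal parts. There are $O(r^4)$.
\end{enumerate}
Thus $|S_*|=O(m)$. By Proposition~\ref{prop:transfer}, it suffices to show that $\cW(\cD_1)$ has no $\eta_1$-rigid track with $L_1$ steps. Suppose that it has one. Below, a hook means a $3K_0$-hook.

Some directed wedge is used at least $31$ times, which gives $30$ consecutive circuits. Group them into two circuits made of $15$ each. By (c), one of these, say $\Gamma$, contains no hook.

A subtrack of $\Gamma$ within one triangle of $\cD_0$ has fewer than $3K_0$ steps and never returns to a line. Indeed, its gates lie on at most $3K_0$ lines, and the first repetition would give a hook. In particular, each of the $15$ circuits meets the skeleton of $\cD_0$. Let $\Gamma'$ run from such a point in the first circuit to such a point in the last. Cut it at the skeleton of $\cD_0$ into \emph{passages}.

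Suppose that a passage starts at a point $z$ in a door of the triangle that it enters. It ends on another side after fewer than $3K_0$ steps, so it has a chord of length at least $\varphi(z)/(3K_0)$. By (d) and Proposition~\ref{prop:cell}(ii), its band has width at most $\sqrt{\eta_1}\,\varphi(z)/(12K_0)$. Lemma~\ref{lem:cap}(iii) makes it $\eta_1$-flexible, a contradiction.

Every passage is therefore a straight crossing of a channel of $\cC_0$, and $\Gamma'$ is a track of $\cC_0$. It is still $\eta_1$-rigid, because the bands of its subtracks can only become wider. It uses the repeated wedge of $\cD_1$ at least $13$ times, and at most once per passage. So at least $13$ passages lie in one triangle of $\cD_0$, and three of them cross the same directed wedge of that triangle.

Some initial part of $\Gamma'$ with at most $L_0$ passages also uses a directed wedge of $\cD_0$ three times. Proposition~\ref{prop:transfer} turns it into an $\eta_0$-rigid track of $\cW(\cD_0)$ with the same property. This contradicts (b).
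\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the set $P$ of Section~\ref{sec:steps}.

\medskip\noindent\emph{Step 1: size.} The sets $V$ and $Q$, the global seed set and $\cC_1$ all have $O(n)$ elements. By Propositions~\ref{prop:term} and~\ref{prop:short}, the global routing has $O(n\sqrt m)$ crossings. Each is realized by $O(\sqrt m)$ points, for a total of $O(mn)$.

Let $N_\Delta$ be the number of caps of $\Delta$. A point of $P_1$ in a door is a seed or lies in just one gate, so $\sum_\Delta N_\Delta=O(n)$. The residual system of $\Delta$ has $O(K_1^2)$ strips and $O(K_1^2+K_1N_\Delta+|Q\cap\Delta|)$ seeds. Its tracks are tracks of the wedge system of the triangulation of $\Delta$, with the same bands. By Corollary~\ref{cor:circuit}, the $1$-rigid ones have at most $12K_1$ steps. Since $K_1$ and $|\cD_1|$ are $O(\sqrt m)$, the number of local crossings is at most a constant times
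\[
\sum_{\Delta\in\cD_1}K_1\bigl(K_1^2+K_1N_\Delta+|Q\cap\Delta|\bigr)\lesssim m^2+mn\lesssim mn.
\]

\medskip\noindent\emph{Step 2: before deletion.} We show that $Y_\Delta^*$ is Gabriel in every triangle of $\cD_2$ in $\Delta$. By construction, it contains $Q\cap\Delta$. Each wedge of $\cD_2$ is partitioned into channel strips and residual strips, and the endpoints of their legs are in $Y_\Delta^*$ by (R1).

Every point of $Y_\Delta^*$ on a leg of one of these strips is a realized point of a crossing through that strip. To see this, note that within $\Delta$, a leg of a channel meets the other legs only at common endpoints. The assertion then follows from (R1) at endpoints, from the construction on the inner legs of channels, and from (R3) on gates and residual legs.

Consider a piece on a leg of a wedge. Its diametral disc lies in the disc centered at the apex whose radius is the length of the leg. The three such discs of the triangle are mutually tangent, so this one meets the boundary only in the legs of its wedge. A point on the opposite leg is excluded by \eqref{eq:compat} if it belongs to the same strip, and by \eqref{eq:encroach} otherwise. Finally, a point of $Y_\Delta^*$ interior to the triangle belongs to $V$. If it were in the diametral disc, its nearest point on that side would be interior to the piece, but that point belongs to $Q$.

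By Lemma~\ref{lem:glue}, all pieces of edges of $\cD_2$ in $\Delta$ are Delaunay for $Y_\Delta^*$, and $Y_\Delta^*$ is Gabriel in $\Delta$.

\medskip\noindent\emph{Step 3: after deletion.} By Proposition~\ref{prop:cell}(iii), the caps of $\Delta$ are disjoint and meet $\partial\Delta$ only in their diameters. Hence $Y_\Delta\cap\partial\Delta=P_1\cap\partial\Delta$. No point of $V$ is deleted, because either it belongs to $P_1$ or its nearest points on the sides of $\Delta$ do. The pieces in gates are unchanged, and the diametral discs of the pieces in doors are the caps, which are now empty. Thus $Y_\Delta$ is Gabriel in $\Delta$.

Suppose that a cap meets an edge of $\cD_2$ in $\Delta$. The endpoints of the edge are in $V$, so the intersection is a full chord. The cap avoids the legs of channels, so the endpoints of the chord lie on residual legs. They are local seeds, and hence belong to $Y_\Delta^*$. They survive because the caps are disjoint open discs.

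Each piece of the edge determined by $Y_\Delta$ is therefore either a chord of an empty cap or an unchanged piece. In both cases it is Delaunay for $Y_\Delta$. These pieces do not cross, so some Delaunay triangulation of $Y_\Delta$ contains all of them.

\medskip\noindent\emph{Step 4: gluing.} All sets $Y_\Delta$ agree with $P_1$ on cell boundaries, so $P\cap\Delta=Y_\Delta$. By Lemma~\ref{lem:glue} applied to $\cD_1$, the triangulations from Step 3 form a Delaunay triangulation of $P$. Its vertices include $V$, and its edges cover the skeleton of $\cD_2$. It therefore conforms to $G$.
\end{proof}

\end{document}
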